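# The growth of harmonic functions on the uniform infinite planar triangulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the harmonic functions of polynomial growth on the uniform infinite planar triangulation. Almost surely, each of them grows like $n^{6m+o(1)}$ in the graph distance for some integer $m$, and every $m\ge1$ contributes exactly two dimensions. In particular, the minimal growth of a nonconstant harmonic function is $n^{6+o(1)}$. This answers, for triangulations, three questions that Benjamini, Duminil-Copin, Kozma and Yadin asked for quadrangulations. The proof rests on a deterministic Liouville theorem for planar graphs, which needs homogenization only at most scales, and on a comparison with Liouville quantum gravity that loses no logarithmic factor.

## 1. Introduction

On a space with Euclidean large-scale geometry, harmonic functions of polynomial growth behave like polynomials. Avellaneda and Lin [AL] proved this for periodic operators. Finite dimensionality holds much more widely, by work of Colding and Minicozzi [CM] and of Kleiner [K]. Benjamini, Duminil-Copin, Kozma and Yadin [BDKY] brought the subject to random graphs. They used entropy to exclude sublinear harmonic functions on supercritical percolation clusters, and they identified the linear ones. Armstrong and Dario [AD] then treated all degrees.

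Random planar maps are not close to a Euclidean space in the graph metric. Questions 1–3 of [BDKY] ask whether the uniform infinite planar quadrangulation (UIPQ) has nonconstant harmonic functions of polynomial growth, what their minimal growth is, and whether those of a given growth form a finite-dimensional space. We answer these questions for the loopless uniform infinite planar triangulation (UIPT) of Angel and Schramm [AS]. Our proof does not cover the UIPQ itself; see Section 6.

A function $u$ is harmonic if $\sum_{y\sim x}(u(y)-u(x))=0$ for every $x$, where edges are counted with multiplicity. Write $\mathbf d(x)$ for the graph distance from the root to $x$.

**Theorem 1.** *Almost surely, the UIPT carries spaces of harmonic functions $\mathbb R=\mathcal P_0\subset\mathcal P_1\subset\cdots$ with $\dim\mathcal P_m=2m+1$ such that, for every nonconstant harmonic function $u$,*
$$\lim_{n\to\infty}\frac{\log\max_{\mathbf d(x)\le n}|u(x)|}{\log n}=\begin{cases}6m,&u\in\mathcal P_m\setminus\mathcal P_{m-1},\\ \infty,&u\notin\bigcup_m\mathcal P_m.\end{cases}$$
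*In particular, if $k>0$ is not a multiple of $6$, the harmonic functions of growth $O(n^k)$ form a space of dimension $2\lfloor k/6\rfloor+1$.*

The walk on the UIPT moves a distance $t^{1/4+o(1)}$ in time $t$ [GH], so the entropy argument cannot exclude growth exponents above $2$. The exponent $6$ comes from conformal geometry. A graph ball of radius $n$ has volume about $n^4$. In $\sqrt{8/3}$-Liouville quantum gravity (LQG), a Euclidean disc of radius $r$ about the root has volume about $r^{2/3}$. The space $\mathcal P_m$ is the counterpart of the harmonic polynomials of degree at most $m$ in the Euclidean coordinate.

### Charts

Let $M$ be a loopless, locally finite triangulation that tiles the plane. A *chart* assigns compact sets $H_x\subset F_x\subset\mathbb C$ to the vertices so that:

- each $H_x$ is nonempty and connected, and $H_x\cap H_y\ne\emptyset$ when $x\sim y$;
- the sets $F_x$ form a locally finite cover of $\mathbb C$;
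- for every $z$, the set $\{x:z\in F_x\}$ is connected in $M$.

Put
$$V(K)=\{x:F_x\cap K\neq\emptyset\},\qquad \mathcal M(K)=\sum_{x\in V(K)}\deg(x)(\operatorname{diam}F_x)^2 .$$

Let $r_n\to\infty$. A continuous function $g$ on an open set $\Omega$ is a *blow-down along $(r_n)$* if there are functions $u_n$ with the following property. For each compact $K\subset\Omega$, the function $u_n$ is eventually harmonic on $V(r_nK)$, and
$$\sup\{|u_n(x)-g(z)|:z\in K,\ r_nz\in F_x\}\to0 .$$

We use three hypotheses.

**(S)** $\max\{\operatorname{diam}F_x:x\in V(B_r)\}=o(r)$.

**(E)** There is $A<\infty$ such that, for every $s>0$ and compact $K$,
$$\limsup_{r\to\infty}\ \sup_{z\in K}\ r^{-2}\mathcal M(B(rz,rs))\le As^2 .$$

**(H)** For each $\theta>0$ there is a set $\mathcal J\subset[0,\infty)$ of lower density at least $1-\theta$ such that every blow-down along a sequence with $\log r_n\in\mathcal J$ is harmonic.

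**Theorem 2.** *If $M$ has a chart satisfying (S), (E) and (H), then there are spaces $\mathcal P_m$ as in Theorem 1 such that $\log\max_{V(B_r)}|u|/\log r$ tends to $m$ for $u\in\mathcal P_m\setminus\mathcal P_{m-1}$, and to infinity for harmonic $u\notin\bigcup_m\mathcal P_m$.*

**Theorem 3.** *On an extension of the probability space, the UIPT almost surely has a chart satisfying (S), (E) and (H), in which $|z|=\mathbf d(x)^{6+o(1)}$ for $z\in F_x$ as $\mathbf d(x)\to\infty$.*

Theorem 1 follows from these two statements.

### Earlier work

Gwynne, Miller and Sheffield proved energy estimates [GMS1] and homogenization [GMS2] for mated-CRT maps. Gwynne, Holden and Sun [GHS] compared these maps with the UIPT through strong approximation, up to polylogarithmic factors. Such factors can change the growth exponent of a harmonic function, so we have to remove them. Sections 3 and 4 build on [GHS] and [GMS1].

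Convergence to LQG of harmonic and circle packing embeddings was recently obtained for tree-weighted maps [H, HY]. For random walk on those maps and on FK–Ising maps, see [O]. Section 5 is a homogenization statement of the same type. We prove it in the almost sure form that Theorem 2 requires, and claim no priority for homogenization as such.

Section 2 combines the compactness method of [AL], a determinant argument in the spirit of [K], and a square tiling version [BSST] of Cartwright's distortion theorem for multivalent functions.

### Organization of the paper

Section 2 proves Theorem 2. Section 3 constructs the chart. Section 4 proves (S), (E) and the distance estimate, and Section 5 proves (H). Section 6 lists open questions.

### Notation

$B(z,s)$ is a closed disc and $B_s=B(0,s)$. The set of edges with an endpoint in $V(K)$ is $E(K)$. We write $|\nabla u(e)|$ for the absolute increment along $e$, and $\operatorname{osc}_r u$ for the oscillation on $V(B_r)$. Constants $c,C$ may change from line to line.

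## 2. Polynomial growth harmonic functions on planar graphs

Assume (S) and (E). All discs below have radius of order $r$ and lie within distance $O(r)$ of the origin, with $r$ large.

If $K$ is closed and connected, then $V(K)$ is connected. A path from a vertex with $H_x$ inside a circle $\mathcal C$ to one with $H_x$ outside must meet $V(\mathcal C)$. Hence the values of a harmonic function on a smaller concentric disc lie between its extreme values on $V(\mathcal C)$.

For edge weights $w\ge0$ and an annulus $\mathcal A=\{a\le|\cdot-z|\le b\}$,
$$\int_a^b\sum_{e\in E(\partial B(z,s))}w(e)\,ds\le\sum_{x\in V(\mathcal A)}\operatorname{diam}F_x\sum_{e\ni x}w(e)\le\Big(2\mathcal M(\mathcal A)\sum_{e\in E(\mathcal A)}w(e)^2\Big)^{1/2}.\tag{1}$$

Choose $p(x)\in H_x$. If $u$ is harmonic on the finite support of $\varphi$, then $\sum|\nabla(\varphi u)|^2=\sum_{xy}u(x)u(y)|\nabla\varphi|^2$. Taking for $\varphi$ a Lipschitz cutoff composed with $p$ and using (E) gives
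$$\sum_{E(B(z,s))}|\nabla u|^2\le C\big(\operatorname{osc}_{V(B(z,2s))}u\big)^2\tag{2}$$
whenever $u$ is harmonic on $V(B(z,2s))$.

A *polygon* is the union of the faces inside a simple cycle. There is a polygon whose interior vertices include $V(B(z,s))$ and whose vertices all lie in $V(B(z,4s/3))$. To construct it, take the faces incident to $V(B(z,s))$ and add the finite components of the remaining faces in the dual graph. The resulting set and its complement are both connected in the dual, so its boundary is a simple cycle. It avoids the infinite connected set $V(\{|\cdot-z|\ge4s/3\})$.

A function $u$ that is harmonic inside a polygon has a *conjugate* $v$ on the faces, defined by
$$v(\text{left of }xy)-v(\text{right of }xy)=u(y)-u(x).$$
The conjugate is harmonic on the dual. Each edge $e$ gives a square $S_e$ of side $|\nabla u(e)|$ in the $(u,v)$-plane. Consecutive edges around a vertex give squares with a common corner. Thus, for a circle $\mathcal C$, the union $\Sigma(\mathcal C)$ of the squares of $E(\mathcal C)$ is connected.

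**Lemma 4.** *Let $u_n$ be eventually harmonic on $V(r_nK)$ for each compact $K\subset\Omega$, and locally uniformly bounded. A subsequence has a blow-down $u$. On each disc in $\Omega$, suitably normalized conjugates converge along a further subsequence to a continuous function $v$.*

*The pair $f=(u,v)$ is in $W^{1,2}_{\rm loc}$ and is differentiable almost everywhere. Wherever it is differentiable, $|\nabla v|\le C_0|\nabla u|$, with $C_0=C_0(A)$. If, for some constants $\alpha,\beta$,*
$$\nabla v=\alpha\nabla u+\beta\nabla^\perp u\quad\text{a.e.},\tag{3}$$
*then $u$ and $v$ are harmonic.*

*Proof.* Place mass $|\nabla u_n(e)|^2$ at $p(x)/r_n$, where $x$ is an endpoint of $e$. By (2), a subsequence of these measures converges to a locally finite measure $\nu$.

By (1), some circle about $z$, with rescaled radius in $(3s/2,2s)$, satisfies
$$\Big(\sum_{E(\mathcal C)}|\nabla u_n|\Big)^2\le C\nu\{s\le|\cdot-z|\le2s\}+o(1).$$
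The maximum principles for $u_n$ and $v_n$ give the same bound for their squared oscillations on $V(r_nB(z,s))$. The mass of this annulus tends to zero with $s$, so Arzelà–Ascoli applies. In the limit,
$$(\operatorname{osc}_{B(z,s)}f)^2\le C\nu(B(z,2s))\le C(\operatorname{osc}_{B(z,5s)}u)^2.\tag{4}$$
The first inequality bounds difference quotients in $L^2_{\rm loc}$. It also gives differentiability almost everywhere, by Stepanov's theorem and differentiation of $\nu$. The two inequalities together give the gradient bound.

If $\beta\ne0$, take the curl of (3) and apply Weyl's lemma. Suppose $\beta=0$, so that $v-\alpha u$ is locally constant. Choose a circle $\mathcal C$ as above, and let $N(t)$ count the edges of $E(\mathcal C)$ along which $u_n$ crosses level $t$. Then $\int N(t)\,dt\le C$.

For generic $t$, the edges crossing level $t$ form dual paths. Along each path, $v_n$ increases by $|\nabla u_n(e)|$ at each edge $e$, so no path closes up. The crossing edges of $E(r_nB(z,s))$ therefore lie on at most $N(t)$ paths that start in $E(\mathcal C)$ and run inside the circle. On each of them $u_n=t+o(1)$, so the total increase of $v_n$ is $o(1)$. Integrating over $t$ shows that the energy on $E(r_nB(z,s))$ is $o(1)$. Hence $\nu=0$, and $f$ is locally constant by (4). ∎

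The same proof applies to a sequence of different graphs whose rescaled charts satisfy the bounds in (S) and (E).

For $m\ge1$ and a polygon $D$, let $\mathcal U_m(D)$ consist of the functions that are harmonic inside $D$ and constant on each of at most $2m+1$ arcs partitioning the boundary vertices. Such a function has two properties.

First, each set $\{u>t\}$ has at most $m$ components, because every component reaches the boundary.

Second, its squares cover almost every point at most $m$ times. Indeed, at most $2m$ boundary edges cross a generic level. That level therefore consists of at most $m$ dual paths, and $v$ is strictly monotone on each.

The next lemma controls the scales about which (H) says nothing.

**Lemma 5.** *There are $r_0$ and $C_m$ such that $\operatorname{osc}_{2r}u\le C_m\operatorname{osc}_ru$ whenever $r\ge r_0$, $u\in\mathcal U_m(D)$ and $V(B_{6r})$ is interior to $D$.*

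*Proof.* Fix $a>\operatorname{osc}_ru$. By (1) and (2), some $\rho\in(r/4,r/2)$ has $\operatorname{diam}\Sigma(\partial B_\rho)\le a':=Ca$, where $C\ge1$. Add constants so that $u$ vanishes at a vertex of $V(\partial B_\rho)$ and $v$ vanishes at an incident face.

Suppose $x_0\in V(B_{2r})$ has $b:=|u(x_0)|>a'$. Then $x_0\notin V(B_r)$, so there is $z_0\in F_{x_0}$ with $r<|z_0|\le2r$. By the maximum principle, a path on which $|u|\ge b$ joins $x_0$ to $\partial D$.

For $|z_0|<s<|z_0|+r/4$, the circle $\partial B(z_0,s)$ meets $\partial B_\rho$, and $V(\partial B(z_0,s))$ meets that path. Hence $\Sigma(\partial B(z_0,s))$ joins $\{|w|\le a'\}$ to $\{|w|\ge b\}$.

Put $\Lambda=\log(b/a')$. Let $\psi(w)$ be $\log|w|$ truncated to $[\log a',\log b]$, and let $\mu$ have density $|w|^{-2}$ on $\{a'<|w|<b\}$. We claim that every square $S$ satisfies
$$\operatorname{osc}_S\psi\le C\big(\sqrt{\mu(S)}+\mu(S)\big).$$
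If $S$ crosses $\{p<|w|<q\}$, its intersection with that annulus contains a quarter disc of radius $(q-p)/4$. When $a'\le p<q\le\min(2p,b)$, this contributes at least $c\log^2(q/p)$ to $\mu(S)$. Dividing the range of $\psi$ on $S$ into equal intervals of length at most $\log2$ proves the claim.

The covering property gives $\sum_e\mu(S_e)\le2\pi m\Lambda$. Apply (1) over the circles $\partial B(z_0,s)$, using its last bound for $\sqrt{\mu(S_e)}$ and its middle bound for $\mu(S_e)$. We obtain
$$\Lambda r/4\le Cr\sqrt{m\Lambda}+o(r)\,m\Lambda .$$
Thus $\Lambda\le Cm$ for large $r$. Let $a\downarrow\operatorname{osc}_ru$. ∎

**Lemma 6.** *Suppose a harmonic polynomial $P$ is the blow-down on $\mathbb C$ of functions $u_n\in\mathcal U_m(D_n)$, where each $V(r_nK)$ with $K$ compact is eventually interior to $D_n$. Then $\deg P\le m$.*

*Proof.* Let $k=\deg P\ge2$. For large $\rho$ there are $2k$ equally spaced rays, numbered cyclically, such that $(-1)^iP\ge1$ on the $i$th ray from radius $\rho$ onward. Fix $t>1+\max_{B_{2\rho}}|P|$. Let $T_i$ be a segment of the $i$th ray from radius $\rho$ to a point where $|P|>t+1$.

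For large $n$, choose vertices $y_i$ and $x_i$ over the inner and outer ends of $r_nT_i$, and a vertex $o$ over the origin. We show that the $x_i$ with $i$ even lie in distinct components of $\{u_n>t\}$, which gives $k\le m$.

Suppose $x_i$ and $x_j$ lie in one component. Draw $K_5$ on $o,y_i,y_{i+1},y_j,y_{j+1}$ in the plane tiled by $M$, as follows.

- Four edges are paths over the radii from $o$.
- Four edges are paths over the arcs of $\partial B_{r_n\rho}$.
- Join $y_i$ to $y_j$ through $V(r_nT_i)$, the set $\{u_n>t\}$, and $V(r_nT_j)$.
- Join $y_{i+1}$ to $y_{j+1}$ through their segments, paths in $\{u_n<-t\}$ to $\partial D_n$, and a curve outside $D_n$.

Any two edges without a common endpoint are disjoint, either by (S) or by the values of $u_n$ on them. No continuous map from $K_5$ to the plane has this property, by the Hanani–Tutte theorem. ∎

From now on assume (H) as well, and write $\|u\|_r=\max_{V(B_r)}|u|$.

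**Lemma 7.** *There is a space of harmonic functions on $M$, of dimension $2m+1$, whose elements satisfy $\|u\|_r\le r^{m+o(1)}$.*

*Proof.* Take $r_n\to\infty$ along which blow-downs are harmonic. Given a harmonic polynomial $P$, let $u_n$ be harmonic on $V(B_{r_n})$ and equal to $P(p/r_n)$ elsewhere. Its energy on $E(B_{2r_n})$ is bounded, by Dirichlet's principle and (E).

About any $z\in\partial B_1$, (1) supplies an arbitrarily small circle on which $u_n$ has small oscillation. This circle leaves $B_1$, so $u_n$ is close to $P(z)$ on it and inside it. Every blow-down in the open unit disc thus has boundary values $P$, and so equals $P$.

Choose a polygon $D_n$ between $V(B_{3r_n/4})$ and $V(B_{r_n})$. We have shown that the functions harmonic inside $D_n$, restricted to $V(B_{r_n/8})$, span a space whose dimension tends to infinity.

Number the boundary vertices of $D_n$ cyclically. The harmonic extensions of the indicators of initial arcs span all these functions. Select $2m$ of them which, together with $1$, are independent on $V(B_{r_n/8})$. The resulting span lies in $\mathcal U_m(D_n)$. By Lemma 5 it restricts injectively to $V(B_{r_0})$.

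Choose bases that are orthonormal in $\ell^2(V(B_{r_0}))$. Lemma 5 lets us pass to pointwise limits, which span a space of dimension $2m+1$.

Let $u$ be a nonconstant element of this space, and put $\Phi(t)=\log\operatorname{osc}_{e^t}u$. For $L\ge1$, Lemma 5 gives
$$\Phi(t+L)-\Phi(t)\le CL\quad\text{for all large }t.$$
Along $t\in\mathcal J$, the functions $e^{-\Phi(t)}(u-u(o))$ have harmonic blow-downs of polynomial growth. Approximating $u$ by elements of $\mathcal U_m(D_n)$ and applying Lemma 6, we see that these are polynomials of degree at most $m$. Consequently
$$\Phi(t+L)-\Phi(t)\le mL+C\quad\text{for all large }t\in\mathcal J,$$
with $C$ independent of $L$ and $\theta$. Integrating the two bounds gives $\limsup\Phi(T)/T\le m+C/L+C\theta$. Let $\theta\to0$ and $L\to\infty$. ∎

**Lemma 8.** *If $u_1,\dots,u_N$ are linearly independent harmonic functions on $M$, then*
$$\liminf_{r\to\infty}\frac{\sum_i\log\|u_i\|_r}{\log r}\ge\sigma_N:=\sum_{i=1}^N\lfloor i/2\rfloor .$$

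*Proof.* Let $e^{-\Psi(t)}$ be the volume of the unit ball of $\|\cdot\|_{e^t}$ in their span. For large $t$, the function $\Psi$ is finite and nondecreasing, and $\Psi(t)\le\sum_i\log\|u_i\|_{e^t}+C$.

Fix $L\ge2$. Replace the norms at radii $e^t$ and $e^{t+L}$ by Euclidean norms within a factor $\sqrt N$. Choose a basis that is orthonormal for the outer norm and orthogonal for the inner one, with inner lengths $s_1\ge\dots\ge s_N$.

Along any sequence in $\mathcal J$ tending to infinity, a subsequence of these bases has harmonic blow-downs on $\{|z|<e^L\}$. Some unit combination of the first $i$ limits has vanishing coefficients on the first $i-1$ terms of
$$1,\ \operatorname{Re}z,\ \operatorname{Im}z,\ \operatorname{Re}z^2,\ \dots$$
It is therefore at most $C_Ne^{-L\lfloor i/2\rfloor}$ on $B_1$, and the same bound holds for $\limsup s_i$.

Hence $\Psi(t+L)-\Psi(t)\ge\sigma_NL-C_N$ for all large $t\in\mathcal J$. Integrate, using monotonicity outside $\mathcal J$, and let $\theta\to0$ and $L\to\infty$. ∎

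*Proof of Theorem 2.* Construct $\mathcal P_m$ by adding to $\mathcal P_{m-1}$ two functions from the space of Lemma 7 that are independent modulo $\mathcal P_{m-1}$. The upper growth exponents of the resulting basis sum to at most $\sigma_{2m+1}$. If $u\notin\mathcal P_m$ is harmonic, apply Lemma 8 to this basis together with $u$. The lower growth exponent of $u$ is then at least $\sigma_{2m+2}-\sigma_{2m+1}=m+1$. ∎

## 3. A chart for the UIPT

### The encoding

Let $(W_i)_{i\in\mathbb Z}$ have independent steps, uniform on
$$\mathsf a=(1,0),\qquad \mathsf b=(0,1),\qquad \mathsf c=(-1,-1).$$
Bernardi, Holden and Sun [BHS, Section 2] build a map $M$ from these letters. At time $i$ there is an active edge $e_i$, with a stack of boundary edges on each side. The letter $\mathsf a$ attaches a triangle to the active edge, puts its new left side on the left stack and activates its new right side. The letter $\mathsf b$ is the mirror image. The letter $\mathsf c$ removes the top edge of each stack, glues the active edge to the older one and activates the younger one.

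They prove that $(M,e_0)$ is the loopless UIPT. It is one-ended, and the degrees of the endpoints of $e_0$ have exponential tails [AS]. By stationarity the same tail bound holds for each $e_i$. We use two features of the construction.

**(W1)** The map $i\mapsto e_i$ enumerates the edges. An $\mathsf a$ or $\mathsf b$ at step $s$, whose edge leaves its stack at step $t$, creates a face with edges $e_{s-1}$, $e_s$ and one of $e_{t-1},e_t$. This oriented face is determined by the letters $s,\dots,t$. The corresponding coordinate of $W$ attains its minimum on $[s-1,t]$ at both ends.

**(W2)** The edges $e_i$ and $e_j$ share a vertex if $j=i+1$, or if a coordinate of $W$ attains its minimum on $[i,j]$ at both ends.

### Facts about Liouville quantum gravity

Put $\gamma=\sqrt{8/3}$ and $Q=2/\gamma+\gamma/2$. Let $h$ be a $\gamma$-quantum cone in its circle average embedding, and write $h_s(z)$ for circle averages. Let $\eta$ be an independent whole-plane space-filling SLE$_6$ from $\infty$ to $\infty$, parametrized by quantum area with $\eta(0)=0$. We quote the following facts.

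**(L1)** [DMS] A constant multiple $Z$ of the boundary length process is a two-sided Brownian motion with the covariance of $W$. It determines $(h,\eta)$ up to rotation. The relation $\eta(s)=\eta(t)$ is generated by the pairs for which a coordinate of $Z$ attains its minimum on $[s,t]$ at both ends. The parametrization and the increments of $Z$ along a segment of $\eta$ are determined by that segment and the field near it.

**(L2)** [DMS] Let $R_b=\sup\{r:h_r(0)+Q\log r=\gamma^{-1}\log b\}$. The pair
$$h(R_b\,\cdot)+Q\log R_b-\gamma^{-1}\log b,\qquad R_b^{-1}\eta(b\,\cdot)$$
has the law of $(h,\eta)$. Since $h_r(0)=-(\gamma+o(1))\log r$ as $r\to\infty$, almost surely $R_b=b^{3/2+o(1)}$.

**(L3)** [DMS, MS, GMS1] In the unit disc, $h$ is a whole-plane Gaussian free field (GFF) with $h_1(0)=0$, minus $\gamma\log|\cdot|$. Near any $z$ with $|z|\notin\{0,1\}$, its law is absolutely continuous with respect to that of a GFF.

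The law of the unparametrized curve is invariant under translations, rotations and dilations. A fixed point is almost surely visited once. Segments have positive area, and segments over disjoint time intervals overlap in zero area. The curve is a function of a second whole-plane GFF $h'$, defined modulo multiples of a fixed constant. Its segment through $z$, up to the exits from a disc, is determined by $h'$ in any neighborhood of that disc.

**(L4)** [GMS1, GHM, HS] There are $q\in(0,1)$ and $c,C>0$ such that, for every $\delta>0$, the following holds with probability $1-O_\delta(\varepsilon^c)$. The set $\eta^{-1}(B_{3/4})$ lies in $[-1/\varepsilon,1/\varepsilon]$, and each segment of duration $\varepsilon$ meeting $B_{3/4}$ satisfies
$$\operatorname{diam}\le\varepsilon^q,\qquad\operatorname{area}\ge\varepsilon^C,\qquad\operatorname{diam}^2\le\varepsilon^{-\delta}\operatorname{area}.$$
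Also, the two segments of Lebesgue area $T$ before and after a fixed point cover the unit disc about that point with probability $1-O(T^{-c})$.

Write $\eta_i=\eta([i,i+1])$. For a coordinate $Y$ of $Z$, let $m_i=\min_{[i,i+1]}Y$. The mated-CRT graph $G$ joins $i<j$ if $\max(m_i,m_j)\le\min_{[i+1,j]}Y$ for either coordinate. By (L1), adjacent cells intersect, and the cells containing a given point are connected in $G$.

**(L5)** [DG] Use cells of duration $\varepsilon$. For each $\delta>0$, with polynomially high probability, the $G$-distance from $0$ to the cells meeting $\partial B_{1/2}$ is at least $\varepsilon^{-1/4+\delta}$, and every cell meeting $B_{1/2}$ is within distance $\varepsilon^{-1/4-\delta}$ of $0$.

By (L2), (L5) and Borel–Cantelli, almost surely
$$|\eta(i)|=d_G(0,i)^{6+o(1)}.\tag{5}$$

### The coupling

We use the dyadic construction of [KMT], with a little added noise. The *root blocks* are $[0,1]$, the intervals $[2^k,2^{k+1}]$ for $k\ge0$, and their reflections. A *block* is a dyadic subinterval of a root block, of length at least one.

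Work with the sum and the difference of the coordinates of $Z$, which are independent. The normalized increments over root blocks, and the normalized midpoint displacements of blocks of length at least two, are independent standard Gaussian vectors $\xi$. For a block of length $m$, replace each of its vectors by
$$\tilde\xi=\sqrt{1-1/m}\,\xi+m^{-1/2}\xi',$$
where the $\xi'$ are independent standard Gaussian vectors.

In a root block, choose the number of letters $\mathsf c$, and then the number of letters $\mathsf a$, by binomial quantile transforms of $-\tilde\xi_1$ and $\tilde\xi_2$. Divide the counts of each block between its halves in the same way, using hypergeometric quantiles. This produces $W$ with the correct law.

We recall the quantile inequality of [KMT]; see also [MZ]. For binomial or hypergeometric laws whose proportions stay away from $0$ and $1$, the quantile transform $X$ of a standard Gaussian $g$ satisfies
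$$|X-\mathbb EX-g\sqrt{\operatorname{Var}X}|\le C(1+g^2).$$

Let $d(J)$ be the distance between the increments of $W$ and $Z$ over a block $J$ of length $m$. Suppose that its vectors $\xi,\xi'$ have norm $O(\lambda)$, where $\lambda\ge1$. Then $d(J)\le C\lambda^2$ if $J$ is a root block. If the increment of $W$ over $J$ is $O(\lambda\sqrt m)$, each half $J'$ satisfies
$$d(J')\le d(J)/2+C\lambda^2.\tag{6}$$
Indeed, the conditional standard deviations of the sum and the difference at the midpoint are $\sqrt{m/2}+O(\lambda)$ and $\sqrt{m/6}+O(\lambda)$, whose leading terms are the Brownian values. Their conditional means are half their totals, up to $O(\lambda^2)$. When $\lambda\ge c\sqrt m$, both bounds are trivial.

Fix a small $\delta>0$. From now on $n$ and $m$ are powers of two exceeding a constant $n_0(\delta)$. Put $E_n=n^{5\delta}$ and $D_n=n^{12\delta}$.

For an integer interval $[a,b]$, define
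$$\operatorname{err}[a,b]=1+\max\big|(W_k-W_l)-(Z_s-Z_t)\big|_\infty,$$
where $k,l\in[a,b]$, $s\in[k,k+1]$ and $t\in[l,l+1]$. Given also a coordinate, put
$$S_Z(y)=\{k\in[a,b]:m_k\le y+\min_{a\le l\le b}m_l\}.$$
Define $S_W(y)$ in the same way from that coordinate of $W$.

An *$n$-fan* in an interval is a run of $\lceil D_n\rceil$ distinct consecutive faces around a vertex, whose intervals $[s-1,t]$ all lie in that interval. By (W1), its existence depends only on the letters in the interval.

Call $i$ *$n$-tame* if $[i-n,i+n]$ has error at most $E_n$, has $|S_Z(6E_n)|\le D_n$ for every subinterval and coordinate, and contains no $n$-fan.

Let $J_n(i)$ be the dyadic interval of length $n$ containing $[i,i+1]$, together with its two neighbors. Suppose it avoids $0$. Call it *heavy* if the splitting rule, run with its vectors $\tilde\xi$, produces an $n$-fan for some choice of letter counts in the three blocks that gives increments at most $2n^{1/2+\delta}$. Let $\pi_n$ be the conditional probability of this event given $Z$. It is a fixed function of the increments of a path of duration $3n$.

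Call a path *$n$-regular* on an interval if:

- $|Z_t-Z_s|\le n^\delta\max(1,|t-s|)^{1/2}$ for all $s,t$;
- on no subinterval is a coordinate within $6E_n$ of its minimum at $n^{11\delta}$ times that are mutually at least $1$ apart;
- $\pi_n\le1/n$ on every subinterval of length $3n$.

These conditions do not refer to the position of the integer grid.

**Lemma 9.** *(a) For every $K$, the path $Z$ is $n$-regular on $[-n^K,n^K]$ with probability $1-O(n^{-K})$.*

*(b) Suppose that, for every $m\ge n$, $Z$ is $m$-regular on $[i-3m,i+3m]$ and the vectors $\xi'$ of the blocks in $J_m(i)$ have norm at most $m^\delta$. Then $i$ satisfies the first two conditions of $n$-tameness. If also $|i|>3n$ and $J_n(i)$ is not heavy, then $i$ is $n$-tame.*

*Proof.* (a) The first condition follows from Gaussian tails.

For the second, round the starting time and the minimum level to integers, which leaves polynomially many choices. Each visit within $6E_n+1$ of that level is followed, with probability at least $c$, by a passage below it within time $E_n^2$. Each choice therefore has probability at most $e^{-cn^\delta}$.

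For the third, there are polynomially many admissible counts, and each has probability at least $e^{-Cn^{2\delta}}$. An unconditioned word of length $3n$ contains an $n$-fan with probability at most $Cne^{-cD_n}$. Hence $\mathbb E\pi_n\le e^{-n^\delta}$. Because of the noise $\xi'$, changing the path uniformly by $y$ changes $\pi_n$ by at most $Cny$. It thus suffices to apply Markov's inequality at starting times in $n^{-20}\mathbb Z$ and to use the Brownian modulus of continuity.

(b) Consider the blocks in $J_n(i)$ and their ancestors, and put $\lambda=\max(|J|,n)^\delta$ for each of them. Induction downward from the roots, using (6), gives $d(J)\le\lambda^3$ as long as $|J|\ge\lambda^4$. This bound also supplies the hypothesis on $W$ needed at the next step. Shorter blocks trivially have $d(J)\le C\lambda^4$.

Any integer subinterval of $[i-n,i+n]$ is a union of $O(\log n)$ blocks, so the error is at most $E_n$. Regularity gives the bound on $S_Z$. Finally, the actual counts in the three blocks are admissible, which gives the last assertion. ∎

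### The chart

A *chord* $\sigma$ is an interval $[a,b]$ with a choice of coordinate, arising either from an edge $ab$ of $G$ or from a face of $M$ with $[a,b]=[s-1,t]$. With $e=\operatorname{err}[a,b]$, put
$$A_\sigma=S_Z(e)\ \subset\ B_\sigma=S_W(2e)\ \subset\ C_\sigma=S_Z(3e).$$
The set $A_\sigma$ contains $a$ and $b$. For a face it also contains $s$ and $t-1$. Consecutive elements of a set $S_Z(y)$ are adjacent in $G$, so $A_\sigma$ and $C_\sigma$ are connected in $G$. By (W2), the edges indexed by $B_\sigma$ form a connected subgraph of $M$.

Say that $\sigma$ *touches* $x$ if $x$ belongs to this subgraph. Define
$$H_x=\bigcup_{\sigma\text{ a face at }x}\ \bigcup_{i\in A_\sigma}\eta_i,\qquad F_x=\bigcup_{\sigma\text{ touches }x}\ \bigcup_{i\in A_\sigma}\eta_i,\qquad T_x=\bigcup_{\sigma\text{ touches }x}C_\sigma .$$
Consecutive faces at $x$ share an edge. Hence $H_x$ is connected, $T_x$ is connected in $G$, and adjacent vertices have intersecting sets $H_x$.

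The set $\{x:z\in F_x\}$ is a union of subgraphs given by sets $B_\sigma$, each containing an edge $e_i$ with $z\in\eta_i$. These indices $i$ are connected in $G$, and the chords of the $G$-edges between them occur in the union. So this set is connected. Compactness and local finiteness will follow from the next lemma and (8).

Call $i$ *$n$-deep* if the $G$-ball of radius $D_n^3$ about $i$ lies in $[i-n/2,i+n/2]$. Let $N(i)$ be the least $n$ such that $i$ is $m$-tame and $m$-deep for all $m\ge n$.

**Lemma 10.** *Let $D=D_{N(i)}$. Every set $C_\sigma$ containing $i$ has at most $D$ elements. At most $4D$ vertices $x$ have $i\in T_x$, and each of them satisfies $\deg x\le D$ and $|T_x|\le2D^2$.*

*Proof.* Put $n=N(i)$. Suppose that $d_G(i,j)\le D^3/2$ and $j\in C_\sigma$. Let $m\ge n$ be minimal with $\sigma\subset[i-m,i+m]$. Tameness gives $|C_\sigma|\le D_m$. Both ends of $\sigma$ are then within $G$-distance $D_m^3$ of $i$, so they lie in $[i-m/2,i+m/2]$. Hence $m=n$.

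For each coordinate, take the maximal subinterval of $[i-n,i+n]$ about $j$ on which $m_k\ge m_j-3E_n$. The set $C_\sigma$ lies in the set $S_Z(6E_n)$ of this interval. Thus the union of all sets $C_\sigma$ containing $j$ has at most $2D$ elements.

If $i\in T_x$, then $x$ is an endpoint of an edge indexed by this union for $j=i$. This leaves at most $4D$ vertices. Now go around $x$, starting from that edge. Each face moves the index by at most $D$ in $G$, so the first $\lceil D\rceil$ faces have their chords in $[i-n,i+n]$. There is no $n$-fan, so $\deg x\le D$. Apply the bound on the union at each edge of $x$ to get $|T_x|\le2D^2$. ∎

Since $\operatorname{diam}F_x\le\sum_{i\in T_x}\operatorname{diam}\eta_i$, Cauchy–Schwarz and Lemma 10 give
$$\mathcal M(K)\le8\sum_{i\in\bigcup_{x\in V(K)}T_x}N(i)^{48\delta}(\operatorname{diam}\eta_i)^2.\tag{7}$$

## 4. The energy estimate

The sum in (7) weights cells roughly by Euclidean area. We therefore need the tail of $N$ at a point chosen from Lebesgue measure. Throughout this section the positive exponents $c,\beta,\kappa$ do not depend on $\delta$, which is chosen last.

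We begin with a crude bound. Fix a large $K$. Almost surely, for all large $m$:

- on $[-m^K,m^K]$, the path $Z$ is $m$-regular, all $|\xi'|\le m^\delta$, and the endpoints of all edges $e_i$ have degree less than $D_m$;
- the $G$-ball of radius $m^{q/4}$ about $0$ lies in $[-m/4,m/4]$.

The first statement follows from Lemma 9 and union bounds. The second follows from (L4) with $\varepsilon=m^{-1/3}$.

Consequently, for large $m$, all $|i|\le m^{K-1}$ are $m$-tame and all $|i|\le m^{q/5}$ are $m$-deep. In particular, with a random constant $C$,
$$N(i)\le C(1+|i|)^{5/q}.\tag{8}$$

Now rescale by (L2) with $b=1/\varepsilon=2^j$, and call a time interval of length $\varepsilon$ a *step*. Regularity and cell indices still refer to the original units. Fix small $\beta,\kappa>0$. Put $\rho=\varepsilon^\beta$, and let $n_1$ be a power of two in $[\varepsilon^{-\beta},2\varepsilon^{-\beta}]$.

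For $z\in B_{1/2}$ and $n\le n_1$, let $s$ be the largest radius below $\rho^2$ at which
$$\exp(\gamma h_s(z)+\gamma Q\log s)=\varepsilon n^{1+\kappa}.$$
Declare $z$ to be $n$-bad if $|z|<2\rho$, or if the left side at radius $\rho^2$ is below $\varepsilon^{1/2}$. Otherwise consider the segment of $\eta$ through $z$, up to its exits from $B(z,s/16)$. Call $z$ *$n$-good* if:

1. this segment lasts at least $4n$ steps on both sides of $z$, and $Z$ is $n$-regular along it;
2. each of its subsegments lasting one step has $\operatorname{diam}\le sn^{-q}$ and $\operatorname{diam}^2\le n^{2\delta}\operatorname{area}$;
3. its part within $n/4$ steps of $z$ covers $B(z,sn^{-q/2})$.

In all other cases $z$ is $n$-bad. By (L1) and (L3), goodness depends only on $h$ and $h'$ in $B(z,\rho^2)$.

Under condition 3, the interior of the small disc is visited at no other time. Conditions 2 and 3 thus imply that the $G$-ball of radius $n^{q/3}$ about the cell $i$ of $z$ lies in $[i-n/2,i+n/2]$. In particular, $i$ is $n$-deep.

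**Lemma 11.** *For every disc $B\subset B_{1/2}$ and every $n\le n_1$, with probability $1-O(\varepsilon^c)$, the $n$-bad points of $B$ have area at most $Cn^{-c}|B|+\varepsilon^c$.*

*Proof.* First consider the reference law of a whole-plane GFF with $h_1(0)=0$ and an independent curve. Take $z=0$, $s=1$ and steps of duration $n^{-1-\kappa}$. We claim that conditions 1–3 fail with probability $O(n^{-c})$.

For the cone at the point $1/2$, conditions 1 and 2 follow from (L4) and Lemma 9(a). The $n/4$ steps on each side have area at least $n^{-C\kappa}$. For small $\kappa$, the last statement of (L4) then gives condition 3. On a disc of radius $1/8$, the translated cone field and the reference field are equivalent Gaussian measures. The density of the latter with respect to the former is in $L^p$ for some $p>1$, so Hölder's inequality proves the claim.

Now fix $z$ with $|z|\ge2\rho$. Condition on both fields outside $B(z,\rho)$ and on $h_{\rho^2}(z)$. The conditional law of $(h-h_{\rho^2}(z),h')$ in $B(z,\rho^2)$ differs from its whole-plane GFF law by $O(\rho^c)$ in mean total variation. Indeed, by the Markov property each field is a zero-boundary field plus a harmonic function. Near the smaller disc, the nonconstant part of that function has Cameron–Martin norm of mean $O(\rho)$. The additive constant of $h'$ contains an independent Gaussian of variance $\log(1/\rho)$, so it is uniform modulo its period up to $O(\rho^c)$.

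The circle average is a Brownian motion in $\log(1/s)$. Stopping it at $s$ and rescaling gives the reference law. For small $\beta$, the requirement at radius $\rho^2$ fails with probability $O(\varepsilon^c)$. Hence the conditional probability $p_z$ that $z$ is $n$-bad, given the fields outside $B(z,\rho)$, satisfies
$$p_z\le Cn^{-c}+Y_z,\qquad Y_z\ge0,\qquad \mathbb EY_z=O(\varepsilon^c).$$

By the Markov property, the variables $\mathbf 1_{\{z\text{ is }n\text{-bad}\}}-p_z$ are orthogonal for points more than $2\rho$ apart. Their integral over $B\setminus B_{2\rho}$ has second moment $O(\rho^2)$. Chebyshev's and Markov's inequalities finish the proof. ∎

**Proposition 12.** *Almost surely the chart satisfies (S) and (E), with a deterministic constant $A$, and $|z|=\mathbf d(x)^{6+o(1)}$ for $z\in F_x$.*

*Proof.* Call a point $z\in\eta_i$ *$n$-fine* if it is $n$-good, $|i|>3n_1$, the interval $J_n(i)$ is not heavy, and the vectors $\xi'$ of its blocks have norm at most $n^\delta$.

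Lemma 11 remains true for the points that are not $n$-fine. The cells with $|i|\le3n_1$ have total area $O(\varepsilon^c)$ by (L4). Given $(h,\eta)$, the last two requirements fail at an $n$-good point with probability at most $2/n$. They are independent for nonoverlapping intervals $J_n(i)$, and each such interval has image of area $O(\varepsilon^c)$. Chebyshev's inequality applies again.

Fix a sufficiently small $c'>0$. Take a union bound over $n$ and over the discs with centers in $\varepsilon^{c'}\mathbb Z^2$ and dyadic radii at least $\varepsilon^{c'}$. Then apply Borel–Cantelli along $\varepsilon=2^{-j}$. We may assume that all these area bounds, and the first statement of (L4), hold for large $j$.

Cells meeting $B_{3/4}$ have $|i|\le\varepsilon^{-2}+1$. By (8) and Lemma 10, if $F_x$ meets $B_{1/2}$, then the cells of $T_x$ have total diameter at most $\varepsilon^{q-C\delta}\le\varepsilon^{q/2}$. Since
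$$\log(R_{2^{j+1}}/R_{2^j})=o(j),\tag{9}$$
this proves (S).

Suppose that $z\in\eta_i$ is $m$-fine for all $n\le m\le n_1$. We claim that $N(i)\le n$. For $K>2/\beta+2$, Lemma 9 and the statements preceding (8) give tameness at all levels $m\ge n$. Goodness gives depth up to $n_1$. For $n_1<m\le\varepsilon^{-11/q}$ we have $D_m^3\le n_1^{q/3}$ if $\delta$ is small, so depth follows from $n_1$-goodness. Larger levels were covered before (8). This proves the claim, and at such a point
$$N(i)^{48\delta}\,\frac{(\operatorname{diam}\eta_i)^2}{\operatorname{area}\eta_i}\le n^{50\delta}.$$
At a point that is not $n_1$-fine, the same quantity is at most $\varepsilon^{-C\delta}$. Integrating over a disc $B$ of our family gives
$$\sum_{\eta_i\subset B}N(i)^{48\delta}(\operatorname{diam}\eta_i)^2\le C|B|+C\sum_{n\le n_1}n^{50\delta}\big(n^{-c}|B|+\varepsilon^c\big)+\varepsilon^{c-C\delta}\le C|B|,$$
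provided $c'$ and $\delta$ are small. Together with (7) and (9), this proves (E).

Finally, by (8) and the statement before it, $N(i)\le k^C$ on the $G$-ball of large radius $k$, with $C$ independent of $\delta$. By Lemma 10, one step in either $G$ or $M$ within this ball can be replaced by at most $k^{C\delta}$ steps in the other graph. The coupling and the chart do not depend on $\delta$. Letting $\delta\to0$ gives $\mathbf d(x)=d_G(0,i)^{1+o(1)}$ for the endpoints $x$ of $e_i$. Now use (5) and (S). ∎

## 5. Blow-downs on the UIPT

**Proof outline.** At a typical point, the gradients of a limiting conjugate pair satisfy a linear relation. Independence of the letters forces this relation to be a local function of $(h,\eta)$. It is then deterministic and invariant under rotations, which gives (3).

Let $Z^j(t)=2^{-j/2}Z(2^jt)$. Let $\zeta^j$ be the curve of (L2) for $b=2^j$, rotated so that $\zeta^j(1)>0$. It is a fixed function of $Z^j$. We give curves the uniform spherical metric on $[-\infty,\infty]$.

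For $a<b$, glue along their common edges the faces whose chords lie in $[2^ja,2^jb]$. Consider functions $u$ on the vertices and $v$ on the faces of this surface that are bounded by $1$ and satisfy the conjugacy relation across each glued edge. Encode such a pair by the compact set
$$\Gamma=\{(2^{-j}i,u(x),v(f)):\ e_i\text{ is an edge and }x\text{ is a corner of a face }f\}.$$
Let $\mathcal K^j$ be the closure of the set of all triples $(a,b,\Gamma)$, with the Hausdorff metric on $\Gamma$. It is a closed subset of a locally compact space, and thus an element of a compact metrizable space under the Fell topology.

For an open interval $I$, write $\mathcal K|_I$ for the triples with $[a,b]\subset I$. By (W1), $\mathcal K^j|_I$ depends only on the letters in $2^jI$.

Let $\mathcal G$ be the set of pairs $(\zeta,\mathcal K)$ for which there are $|\alpha|,|\beta|\le C_0$ with the following property. For each $(a,b,\Gamma)\in\mathcal K$, there is a pair $f$ of harmonic functions on
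$$\Omega_{a,b}=\mathbb C\setminus\zeta(\mathbb R\setminus(a,b))$$
that is bounded by $1$, satisfies (3), and has $w=f(\zeta(t))$ whenever $(t,w)\in\Gamma$ and $\zeta(t)\in\Omega_{a,b}$.

The set $\mathcal G$ is closed. Indeed, a compact subset of $\Omega_{a,b}$ lies in the corresponding domains of all nearby curves and intervals, and bounded harmonic functions form a normal family.

**Lemma 13.** *Every subsequential limit in law of $(\zeta^j,\mathcal K^j)$ is supported on $\mathcal G$.*

*Proof.* Pass to a joint limit $(Z,\zeta,\mathcal K)$ of $(Z^j,\zeta^j,\mathcal K^j)$. By Skorokhod's theorem and Proposition 12, along a further subsequence we may assume almost sure convergence, with the bounds (S) and (E) for the rescaled charts. Applying an independent uniform rotation, we may also identify $\zeta$ with $\eta$ and recover $h$.

The rescaled walk converges to $Z$. Therefore the increments of $Z$, together with $\mathcal K$, are invariant in law under all time translations. Their restrictions to disjoint open intervals are independent.

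Let $(a,b,\Gamma)\in\mathcal K$. Over a compact subset of $\Omega_{a,b}$, the approximating surfaces eventually contain every face. Lemma 4 shows that $\Gamma$ is there the graph of $f\circ\eta$, for a pair $f$ with the properties listed in that lemma.

Suppose $z$ is visited only at time $\tau$. Let $\Lambda(z)$ consist of all multiples of the derivatives $(\nabla u(z),\nabla v(z))$, over the pairs that have $a<\tau<b$ and are differentiable at $z$. Discrete pairs can be restricted and averaged. Hence $\Lambda(z)$ is a linear subspace of $\mathbb R^2\times\mathbb R^2$, and it is determined by $\eta|_I$ and $\mathcal K|_I$ for any open $I\ni\tau$. By Lemma 4, its elements satisfy $|p_2|\le C_0|p_1|$. Membership in $\Lambda(z)$ is an analytic condition, so $\Lambda$ is jointly universally measurable.

*The space $\Lambda(z)$ is determined by $(h,\eta)$.* Given $(h,\eta)$, its values at two distinct points are independent, since they depend on disjoint time intervals. For a bounded measurable $\varphi$, the integral of $\varphi(\Lambda(z))$ over any disc therefore has conditional variance zero. It follows that, for almost every $z$, the conditional law of $\Lambda(z)$ is a point mass.

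*This conditional law is deterministic and invariant under rotations.* For fixed $t$ and $\ell$, the conditional law of the translate of $\mathcal K|_{(t-\ell,t+\ell)}$ by $-t$ depends only on the increments of $Z$ on that interval. By stationarity, one kernel works for every $t$. On the event $|t-\tau|<\ell$, this kernel and the curve give the conditional law of $\Lambda(z)$.

By Fubini's theorem we may average this expression over $t\in(\tau-\ell,\tau+\ell)$. We obtain a formula $\Psi_\ell$ involving only
$$\eta(\tau+\cdot)-z\quad\text{and}\quad Z(\tau+\cdot)-Z(\tau)\qquad\text{on }(-2\ell,2\ell).$$
The formula does not depend on $z$ and commutes with rotations of the curve.

By (L1) and (L3), the limit of $\Psi_{2^{-k}}$, including its existence, is determined by $h$ and $h'$ in arbitrarily small neighborhoods of $z$. The germ $\sigma$-field of a GFF at a point is trivial. Under the reference law of Lemma 11, this limit is thus deterministic. It is invariant under rotations because that law is. Absolute continuity transfers the conclusion to the cone at every $z$ with $|z|\notin\{0,1\}$.

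Thus $\Lambda(z)=\Lambda_0$ almost everywhere, for a deterministic subspace $\Lambda_0$ that is invariant under rotations. Since $|p_2|\le C_0|p_1|$ on $\Lambda_0$, either $\Lambda_0=\{0\}$ or
$$\Lambda_0=\{(p,\alpha p+\beta p^\perp):p\in\mathbb R^2\}.$$
In both cases every pair $f$ satisfies (3), with the same constants. Lemma 4 shows that it is harmonic. ∎

*Proof of Theorem 3.* It remains to prove (H). Remove from $\mathcal K^j$, and from the definition of $\mathcal G$, the triples with $0\in[a,b]$. Put
$$\chi_j=\min\{1,\operatorname{dist}((\zeta^j,\mathcal K^j),\mathcal G)\}.$$
Lemma 13 gives $\mathbb E\chi_j\to0$. We claim that almost surely
$$\frac1n\sum_{j\le n}\chi_j\to0.\tag{10}$$

Keep only the triples with $[a,b]\subset\pm[1/T,T]$. For large $T$, this changes $\mathcal K^j$ by a uniformly small distance. Likewise, approximate $\zeta^j$ by a fixed function of the increments of $Z^j$ on $\pm[1/T,T]$. Brownian scaling is ergodic, so the limiting average error of this approximation is as small as we like.

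Each root block is coupled using only its own Brownian increments and noise. The resulting approximations of $\chi_j$ therefore have finite range of dependence in $j$, and they obey the strong law of large numbers. This proves (10). Hence $\chi_j\to0$ along a set of indices of density one.

Choose a compact set $\mathcal Q$ of curves, of probability close to one, all of which fill the plane and visit almost every point exactly once. The increments $\Delta_j=\log(R_{2^{j+1}}/R_{2^j})$ are nonnegative, stationary and ergodic, and they have finite positive mean by (L2). From our set of density one, keep the indices with $\zeta^j\in\mathcal Q$ and $\Delta_j\le L$. Let $\mathcal J$ be the union of the corresponding intervals $[\log R_{2^j},\log R_{2^{j+1}}]$. By the ergodic theorem, its lower density exceeds $1-\theta$ if $\mathcal Q$ and $L$ are large enough.

Let $u$ be a blow-down along a sequence with $\log r_n\in\mathcal J$. After passing to a subsequence and applying a rotation and a dilation, it is a limit in the coordinates of $\zeta^j$, where $(\zeta^j,\mathcal K^j)\to(\zeta,\mathcal K)\in\mathcal G$ and $\zeta\in\mathcal Q$. On a small disc, Lemma 4 supplies a limiting conjugate $v$.

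Almost every $z$ in this disc is visited at a single time $\tau\neq0$. Restrict a multiple of the discrete pair to a short interval $[a,b]$ about $\tau$. Any limit of its graphs belongs to $\mathcal K$, and $z\in\Omega_{a,b}$. Hence $(u,v)$ satisfies (3) near $z$, with constants that do not depend on $z$. By Lemma 4, $u$ is harmonic. ∎

## 6. Open questions

Our chart uses an encoding by a walk with independent steps, and we know of no suitable encoding for quadrangulations. The original questions of [BDKY] are therefore not settled here.

**Question 1.** Does Theorem 1 hold for the UIPQ, with the same exponent $6$?

The term $o(1)$ prevents us from computing the dimension when $k$ is a multiple of $6$. The circle average of the field suggests the size of this term.

**Question 2.** For nonconstant $u\in\mathcal P_1$, does
$$\frac{\log\max_{\mathbf d(x)\le n}|u(x)|-6\log n}{\sqrt{\log n}}$$
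converge in law to a Gaussian variable?

## References

[AS] O. Angel and O. Schramm, Uniform infinite planar triangulations, *Comm. Math. Phys.* (2003).

[AD] S. Armstrong and P. Dario, Elliptic regularity and quantitative homogenization on percolation clusters, *Comm. Pure Appl. Math.* (2018).

[AL] M. Avellaneda and F.-H. Lin, Un théorème de Liouville pour des équations elliptiques à coefficients périodiques, *C. R. Acad. Sci. Paris* (1989).

[BDKY] I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, Disorder, entropy and harmonic functions, *Ann. Probab.* (2015).

[BHS] O. Bernardi, N. Holden and X. Sun, Percolation on triangulations: a bijective path to Liouville quantum gravity, *Mem. Amer. Math. Soc.* (2023).

[BSST] R. Brooks, C. Smith, A. Stone and W. Tutte, The dissection of rectangles into squares, *Duke Math. J.* (1940).

[CM] T. Colding and W. Minicozzi, Harmonic functions on manifolds, *Ann. of Math.* (1997).

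[DG] J. Ding and E. Gwynne, The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds, *Comm. Math. Phys.* (2020).

[DMS] B. Duplantier, J. Miller and S. Sheffield, Liouville quantum gravity as a mating of trees, *Astérisque* (2021).

[GHM] E. Gwynne, N. Holden and J. Miller, An almost sure KPZ relation for SLE and Brownian motion, *Ann. Probab.* (2020).

[GHS] E. Gwynne, N. Holden and X. Sun, A mating-of-trees approach for graph distances in random planar maps, *Probab. Theory Related Fields* (2020).

[GH] E. Gwynne and T. Hutchcroft, Anomalous diffusion of random walk on random planar maps, *Probab. Theory Related Fields* (2020).

[GMS1] E. Gwynne, J. Miller and S. Sheffield, Harmonic functions on mated-CRT maps, *Electron. J. Probab.* (2019).

[GMS2] E. Gwynne, J. Miller and S. Sheffield, The Tutte embedding of the mated-CRT map converges to Liouville quantum gravity, *Ann. Probab.* (2021).

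[H] N. Holden, The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity, arXiv:2610.10501.

[HS] N. Holden and X. Sun, SLE as a mating of trees in Euclidean geometry, *Comm. Math. Phys.* (2018).

[HY] N. Holden and P. Yu, The circle packing and Riemann uniformization embedding of the tree-weighted planar maps converges to Liouville quantum gravity, arXiv:2610.10505.

[K] B. Kleiner, A new proof of Gromov's theorem on groups of polynomial growth, *J. Amer. Math. Soc.* (2010).

[KMT] J. Komlós, P. Major and G. Tusnády, An approximation of partial sums of independent RV's, and the sample DF. I, *Z. Wahrsch. Verw. Gebiete* (1975).

[MZ] D. Mason and H. Zhou, Quantile coupling inequalities and their applications, *Probab. Surv.* (2012).

[MS] J. Miller and S. Sheffield, Imaginary geometry IV: interior rays, whole-plane reversibility, and space-filling trees, *Probab. Theory Related Fields* (2017).

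[O] OpenAI, *A linear clock for random walk on tree-weighted planar maps* and *Random walks on critical FK–Ising maps and Liouville Brownian motion*, preprints (2026).
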